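# Simple Lyapunov spectrum for typical smooth conservative systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a prevalent, hence dense, set of $C^\infty$ volume preserving or symplectic diffeomorphisms of a compact manifold, we show that the Lyapunov spectrum is simple at Lebesgue almost every point with a positive exponent. No domination is assumed. It follows that nonuniform hyperbolicity is $C^r$-dense, $1\le r\le\infty$, among partially hyperbolic symplectomorphisms, whatever the dimension of the center.

&nbsp;

Most results on physical measures beyond uniform hyperbolicity start from a hypothesis on the Lyapunov exponents. In [Bur], Burguet treats partially hyperbolic attractors whose center bundle is a dominated sum of lines. The center exponents are then simple, so at most one of them vanishes. He shows that almost every point either belongs to the basin of an ergodic hyperbolic SRB measure or has an empirical measure with a non-hyperbolic SRB component. He obtains finiteness when all SRB measures are hyperbolic. Other sufficient conditions have been found since [CM, COSY].

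One would like to know that simple, nonzero exponents need not be assumed, because typical smooth systems have them (see [Pes] for such genericity questions). We prove simplicity for typical conservative systems, where the relevant SRB measure is the volume restricted to the points with a positive exponent. In the symplectic case this also gives hyperbolicity.

Let $\mathbf M$ be a compact boundaryless manifold of dimension $d\ge2$, endowed with either a smooth volume or a symplectic form. Let $m$ be the associated probability measure, and let $\mathcal D$ be the group of $C^\infty$ diffeomorphisms preserving the given structure.

**Theorem 1.** *Every neighborhood of the identity in $\mathcal D$ carries a compactly supported probability $\mathbb P$ with the following property. For every $f\in\mathcal D$ and $\mathbb P$-almost every $h$, the map $g=f\circ h$ satisfies, at Lebesgue almost every $x$:*

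- *either all Lyapunov exponents of $x$ vanish,*
- *or $x$ has $d$ distinct Lyapunov exponents.*

In particular this dichotomy holds on a $C^\infty$-dense subset of $\mathcal D$. The first case is excluded when $g$ has a dominated splitting.

**Theorem 2.** *Assume $\mathbf M$ is symplectic.*

1. *For $g$ as in Theorem 1, almost every point with a positive exponent lies in the basin of an ergodic hyperbolic SRB measure.*
2. *Let $r\in\{1,2,\dots,\infty\}$. Every partially hyperbolic $C^r$ symplectomorphism is a $C^r$-limit of smooth symplectomorphisms whose exponents are simple and nonzero almost everywhere.*

Positivity and simplicity of exponents are well understood for linear cocycles over a fixed base with some hyperbolicity [BV, Via, ASV]. The derivative cocycle is harder, because it cannot be perturbed without changing the base. To our knowledge, the closest results to Theorem 2 are those of Avila–Viana [AV], Marin [Mar] and Liang–Marin–Yang [LMY]. They concern two-dimensional centers and use accessibility and bunching. Shub and Wilkinson [SW] removed a zero exponent near a special system; see [SVV] for developments under regularity assumptions on the splitting. In the $C^1$ topology, Baraviera and Bonatti [BB] remove zero integrated exponents of dominated bundles in the volume preserving case. By contrast, $C^1$-generic symplectomorphisms have zero center exponents [Boc].

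We follow the scheme of Furstenberg and Ledrappier [Led]: a multiple exponent produces a measurable algebraic structure which is invariant under stable and unstable holonomies. The difficulty is that this structure has no a priori regularity along the neutral directions. We show that, almost surely, different itineraries of one orbit family are displaced almost independently in these directions, and that this forces a Hölder property. A Hölder structure would in turn cause more coincidences between orbit segments than the randomness allows.

That a neutral direction is typically smoothed by the unstable dynamics is an idea of Tsujii [Tsu], who used it for surface endomorphisms. Our second moment estimate is in the spirit of [PS], and perturbations at isolated points of an orbit are used in [KH].

Sections 1 and 2 introduce the perturbations and the Pesin blocks. In Section 3 we reduce both theorems to Propositions 3 and 4, which are proved in Sections 4 and 5.

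## 1. Random perturbations

We embed $\mathbf M$ in $\mathbb R^D$ and use Euclidean distances. Linear maps defined on a tangent space are extended to $\mathbb R^D$ by orthogonal projection. The distance $d_{C^1}$ includes the distance between inverses. We write $x_t$ for the $t$-th iterate of $x$ when the map is clear.

Fix a finite atlas of Moser or Darboux charts, and let $\mathfrak h$ be $\mathfrak{sl}_d$ or $\mathfrak{sp}_d$ accordingly. For each *level* $i\ge i_0$, put $\rho_i=2^{-i}$ and $a_i=e^{-i^{3/2}}$, and choose a $\rho_i$-dense set of $O(\rho_i^{-d})$ points, called *sites*.

Let $q$ be a site of level $i$. View $\omega_q\in\mathbb R^d\oplus\mathfrak h$ as an affine vector field in a chart centered at $q$. Cutting off its Hamiltonian or a primitive, we get a conservative field supported in $B(q,4\rho_i)$ and unchanged on $B(q,3\rho_i)$. It is linear in $\omega_q$ and has $C^r$ norm at most $C_r\rho_i^{-r}|\omega_q|$. Let $h_q$ be its time $a_i$ map. Listing the sites by nondecreasing level, we set
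$$g=f\circ h_{q_1}\circ h_{q_2}\circ\cdots .$$

All coordinates $\omega_e$ of the $\omega_q$ are independent, with the law of $\sum_{l\ge1}2^{-l}U_l$, where the $U_l$ are independent and uniform on $[-1,1]$. This law has a bounded density, and its Fourier transform decays faster than any power. For $\tau=2^{-b}$, splitting the series gives $\omega_e=\omega_e^\flat+\tau\omega_e^\sharp$, where $\omega_e^\sharp$ has the same law and is independent of $\omega_e^\flat$.

Since $\sum_i a_i\rho_i^{-d-r}<\infty$ for every $r$, the composition converges. The possible maps $g$ form a compact set $\mathcal G\subset\mathcal D$, and $h=f^{-1}g$ is close to the identity when $i_0$ is large. We let $\mathbb P$ be the law of $h$.

**Lemma 1.** *Let $q$ be a site of a large level $i$.*

1. *If $d(x,q)>5\rho_i$, the germ of $g$ at $x$ does not depend on $\omega_q$.*
2. *If $d(x,q)\le\rho_i$, the map $\omega_q\mapsto(g(x),D_xg)$ multiplies distances by a factor between $a_i/C$ and $Ca_i$. Its target, the manifold of conservative $1$-jets at $x$, has the same dimension as its source.*
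3. *Let $g_\flat$ be obtained by setting $\omega^\sharp_e=0$ for all coordinates of level $i$, and let $V_e=\partial g/\partial\omega_e$ evaluated at $g_\flat$. Then $d_{C^1}(g,g_\flat)\le\tau$ and $g=g_\flat+\tau\sum_e\omega_e^\sharp V_e+O(\tau^2)$.*

*Proof.* Write $g=g_1h_qg_2$. The maps $g_1^{\pm1},g_2^{\pm1}$ are uniformly $C^2$, and $g_2$ moves points by less than $\rho_i$. Near $g_2(x)$, the map $h_q$ is the identity in case 1, and the affine map $\exp(a_i\omega_q)$ in case 2. The last item is Taylor's formula, since $a_i\rho_i^{-d-2}\to0$. ∎

We fix $\Gamma\ge1$ such that, for $g,g'\in\mathcal G$ and $t\ne0$, the map $g^t$ is $e^{\Gamma|t|}$-Lipschitz and
$$\|D_xg^t-D_{x'}g'^t\|\le e^{\Gamma|t|}\big(d(x,x')+d_{C^1}(g,g')\big).$$

## 2. Pesin blocks

### 2.1. Tempered points

Fix $\chi\in(0,1)$, multiplicities $d_1,\dots,d_k$, and numbers $\lambda_1>\dots>\lambda_k$ in $[-2\Gamma,2\Gamma]$ with $\lambda_1>0>\lambda_k$. We assume that distinct elements of $\{0,\lambda_1,\dots,\lambda_k\}$ are at least $\chi$ apart. In the symplectic case the list is symmetric. Put $\alpha=\chi/(10\Gamma)$ and let $0<\eta\ll\alpha\chi$.

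For $c\ge1/\eta$, we call $x$ *$c$-tempered* for $g$ if there is a splitting $T_x\mathbf M=\bigoplus E_i$, with $\dim E_i=d_i$, such that the projections $\pi_i(t)$ of its image under $D_xg^t$ satisfy
$$\|D_{x_t}g^{t'}\pi_i(t)\|\le c\,e^{\lambda_it'+\eta(|t|+|t'|)}\qquad(t,t'\in\mathbb Z).$$
Then $x_t$ is $ce^{\eta|t|}$-tempered. A Lyapunov regular point with these multiplicities, and with exponents within $\eta/2$ of the $\lambda_i$, is $c$-tempered for some $c$. We group the $E_i$ into $E^u,E^0,E^s$ according to the sign of $\lambda_i$, and put $E^{cu}=E^u\oplus E^0$.

The next lemma is Brin's Hölder estimate [BP] in finite time form.

**Lemma 2.** *Let $x,x'$ be $c$-tempered for $g,g'$, with $d(x,x')\le\theta<1$. Assume $\|D_xg^t-D_{x'}g'^t\|\le\theta e^{\Gamma|t|}$ for $1\le|t|\le|\log\theta|$. Then $\|\pi_i-\pi_i'\|\le Cc^2\theta^\alpha$.*

*Proof.* For $j\neq i$, choose $t$ with $|t|=\lfloor|\log\theta|/5\Gamma\rfloor$ and $(\lambda_i-\lambda_j)t\le-\chi|t|$. Then
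$$\|\pi_j\pi_i'\|\le\|Dg^{-t}\pi_j(t)\|\,\|D_xg^t\pi_i'\|\le Cc^2\big(e^{-\chi|t|/2}+\theta e^{4\Gamma|t|}\big)\le Cc^2\theta^\alpha .$$
Finally $\pi_i-\pi_i'=\sum_{j\ne i}(\pi_i\pi_j'-\pi_j\pi_i')+O(c\theta)$. ∎

We use two facts from Pesin theory [BP, Chapters 7 and 8]. Both allow zero exponents, and both have unstable counterparts. The powers of $c$ come from the distortion of Lyapunov charts and do not depend on $\eta$.

**(P1)** A $c$-tempered point $y$ has a local stable manifold $W^s(y)$. It is a graph of $C^2$ norm at most $c^C$ over the ball of radius $c^{-C}$ in $E^s(y)$. Its points satisfy $d(z_t,z_t')\le c^Ce^{-\chi t/2}d(z,z')$ for $t\geq 0$. It contains every $z$ such that $d(z_t,y_t)\le c^{-2C}e^{-\chi t/2}$ for all $t\ge0$.

**(P2)** The holonomy $z\mapsto z'$ along these manifolds between smooth transversals $N,N'$ is absolutely continuous, with Jacobian
$$\lim_t \operatorname{Jac}(D_zg^t|T_zN)\big/\operatorname{Jac}(D_{z'}g^t|T_{z'}N').$$

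Suppose $z,z'\in W^s(y)$ are $\theta$-close to $y$ and both tangent spaces are $\theta$-close to $E^{cu}(y)$, with $\theta\le c^{-2C}$. Their $t$-th iterates are then $c^C\theta e^{-\chi t/4}$-close to $E^{cu}(y_t)$, so the Jacobian in (P2) is $1+O(c^C\theta)$.

### 2.2. Blocks and isolated times

For orbit segments of length $n$ we always use the level $i=\lceil\sqrt n\rceil$, and we write $\rho=\rho_i$. Note that $\rho_i$ and $a_i$ are $e^{-o(n)}$. Put $\beta=\chi/(100d\Gamma)$.

Fix $c$, a chart $\mathbb R^u\times\mathbb R^0\times\mathbb R^s$ in which $m$ has constant density, and a small closed ball in this chart. The *block* $\Lambda(g)$ is the set of $c$-tempered points $x$ of this ball such that:

- $E^u,E^0,E^s$ make angles at most $1/100$ with the corresponding coordinate subspaces;
- for every $n\ge c$, at most $\beta n$ of the points $x_0,\dots,x_n$ are at distance less than $7\rho$ from another one.

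The set $\{(g,x):x\in\Lambda(g)\}$ is compact. We take the ball so small that the local unstable manifolds of $\Lambda(g)$ contain graphs of slope at most $1$ over a fixed cube $I\subset\mathbb R^u$. These graphs cover $\Lambda(g)$ and are pairwise disjoint or equal.

The second condition holds for some $c$ at almost every point with a positive exponent. Indeed, the corresponding ergodic components have positive entropy by Pesin's formula. By the Ornstein–Weiss theorem for Bowen balls [Var], the first return time of a typical point to its own $(b,r)$-Bowen ball grows exponentially in $b$ when $r$ is small. As $g^{\pm1}$ is Lipschitz, the return times to $B(x,7\rho)$ under $g^{\pm1}$ eventually exceed a negative power of $\rho$, hence exceed $n$. Birkhoff's theorem then gives the condition.

Given a finite set $\Sigma$, we call $t\in[\beta n,(1-\beta)n]$ an *isolated time* of $x$ if $x_t$ is at distance more than $6\rho$ from $\Sigma$ and from all $x_{t'}$ with $t'\in[0,n]\setminus\{t\}$.

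**Lemma 3.** *Let $n$ be large, $g\in\mathcal G$, $1\le p\le d$ and $\sharp\Sigma\le n^2$. Consider the points $x$ such that $\|\wedge^pD_xg^n\|\ge e^{\chi n/2}$ and at most $\beta n$ of $x_0,\dots,x_n$ are within $6\rho$ of another one. Those with no isolated time form a set of measure at most $e^{-\chi n/4}$.*

*Proof.* Yomdin's theorem [Yom] gives $r_0>0$ such that the image under $g^n$ of the part of a coordinate $p$-disc lying in an $(n,r_0)$-Bowen ball has volume at most $Ce^{\chi n/10}$. This is uniform on the $C^\infty$-compact set $\mathcal G$. By Fubini's theorem, the integral of $\|\wedge^pDg^n\|$ over such a Bowen ball is at most $Ce^{\chi n/10}$.

A point as in the statement with no isolated time is within $6\rho$ of $\Sigma$ at all but $3\beta n+3$ times. Cut $[0,n]$ into intervals of length $b=\lfloor n^{1/3}\rfloor$. On an interval containing a visit near $\Sigma$, the time and place of the visit determine the orbit up to $6\rho e^{\Gamma b}=o(1)$. This leaves $bn^2$ choices. On any other interval there are $Ce^{d\Gamma b}$ choices at precision $r_0/2$. So our set is covered by $e^{3\beta d\Gamma n+o(n)}$ Bowen balls, and it has measure at most $Ce^{-2\chi n/5}$ in each. ∎

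## 3. Invariant structures for multiple exponents

### 3.1. The invariance principle

Let $E\subset\mathbb R^D$ have dimension at least $2$. A *structure* on $E$ is one of the following, up to a scalar:

- a nonzero positive semidefinite element of $\operatorname{Sym}^2E$;
- a product of $N$ nonzero decomposable $l$-vectors in $\operatorname{Sym}^N\wedge^lE$, where $0<l<\dim E$.

The structures of a given *type* (the first case, or a pair $(l,N)$) form a compact set $Y(E)$. It lies in the projective space of $\mathbb V=\operatorname{Sym}^2\mathbb R^D$ or $\operatorname{Sym}^N\wedge^l\mathbb R^D$, on which we use a fixed metric.

No structure is fixed by $\mathrm{SL}(E)$ or by a symplectic group $\mathrm{Sp}(E)$. Indeed these groups are connected, irreducible and noncompact.

Each probability $\nu$ on the projective space of $E$ determines a structure, measurably and equivariantly under linear isomorphisms. If $\nu$ charges a proper subspace, consider the charged subspaces of least dimension and keep the finitely many of largest mass. Otherwise, take the unique minimum of the proper, strictly geodesically convex function $Q\mapsto\int\log(\langle Q^{-1}v,v\rangle/|v|^2)\,d\nu$ on positive matrices of determinant one.

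For $g\in\mathcal G$, let $X_0$ be the set of Lyapunov regular points with a positive exponent. Let $X_1\subset X_0$ be the set where the multiplicities are $d_1,\dots,d_k$. Fix an index $i_*$ with $d_{i_*}\ge2$, and write $E=E_{i_*}$, $\pi=\pi_{i_*}$, $\lambda=\lambda_{i_*}$.

The next lemma is a form of Ledrappier's invariance principle [Led]. We include a proof that needs no integrability of the frames.

**Lemma 4.** *After removing an invariant null set from $X_0$, there is a measurable structure $\sigma(x)$ on $E(x)$, $x\in X_1$, such that:*

1. *$D_xg\,\sigma(x)=\sigma(gx)$;*
2. *a point of $X_0$ on the stable manifold of $x\in X_1$ belongs to $X_1$, and its structure has the same type;*
3. *if $x,x'\in X_1$ are $c$-tempered and $d(x_t,x'_t)\le\theta e^{-\chi|t|/2}$ for all $t\ge0$, or for all $t\le0$, then $d(\sigma(x),\sigma(x'))\le Cc^3\theta^\alpha$.*

*Proof.* We may assume that each point is generic, in both time directions, for an ergodic measure with the same spectrum. The spectrum is then constant on stable and unstable manifolds.

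For $x,x'\in X_1$ on one stable manifold, put $H_t=D_{x'_t}g^{-t}\,\pi'(t)\,D_xg^t\,\pi(0)$. We have
$$H_{t+1}-H_t=Dg^{-t-1}\pi'(t+1)\,\big(D_{x_t}g-D_{x'_t}g\big)\,Dg^t\pi(0).$$
Regular points are tempered for every $\eta$, so $H_t$ converges to a map $H_{x,x'}:E(x)\to E(x')$. These holonomies commute with $Dg$. They satisfy $H_{x',x''}H_{x,x'}=H_{x,x''}$, because $\pi(t)-\pi'(t)$ is exponentially small by Lemma 2. In the situation of item 3, the same formula and Lemma 2 give $\|H_{x,x'}-\pi(0)\|\le Cc^3\theta^\alpha$.

By the Krylov–Bogolyubov argument, there is a $Dg$-invariant measurable family of probabilities $\nu_x$ on the projective spaces of $E(x)$. It suffices to show that $\nu$ is invariant under stable holonomies. The same argument then applies to $g^{-1}$, and we let $\sigma(x)$ be the structure determined by $\nu_x$.

By [LS], there is a measurable partition $\xi$ subordinate to the stable manifolds such that $g\xi(x)\subset\xi(gx)$, the partitions $g^t\xi$ increase to the partition into points, and the sets $g^{-t}\xi(g^tx)$ exhaust the stable manifold of $x$. Let $\mathcal B_t$ be the $\sigma$-algebra of $g^t\xi$. Choose measurably a frame of $E$ at one point of each atom, and transport it by holonomy. In these frames, the cocycle $A^{-t}(x)$ representing $D_xg^{-t}|E$ is $\mathcal B_t$-measurable.

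Let $\psi$ be a Lipschitz function on projective space. Let $\varphi$ be bounded and $\mathcal B_1$-measurable, with zero conditional expectation on $\mathcal B_0$. For each fixed direction $v$,
$$M_n(x,v)=\sum_{t<n}\varphi(g^{-t}x)\,\psi(A^{-t}(x)v)$$
is a martingale with bounded increments.

Fix $\theta>0$. Since $E$ carries a single exponent, $A^{-t}(x)$ acts on directions with Lipschitz constant at most $e^{\theta n}$ outside a set of measure $o(1)$, uniformly in $t\le n$. Azuma's inequality on an $e^{-2\theta n}$-net of directions therefore gives
$$\int\sup_v|M_n(x,v)|\,dm\le C\sqrt\theta\,n+o(n).$$
By invariance, $\iint M_n\,d\nu_x\,dm=n\int\varphi(x)\nu_x(\psi)\,dm$. As $\theta$ is arbitrary, the last integral vanishes.

Replacing $g$ by its powers allows $\varphi$ to be $\mathcal B_t$-measurable for any $t$. Thus $\nu_x$ is $\mathcal B_0$-measurable, which is the required invariance. ∎

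### 3.2. Two propositions

Put $\epsilon=\alpha/100$. Given $\chi$ and a type, we choose a large integer $K$ (specified in Section 5), then a small $\kappa>0$, then a much smaller $\eta$. The $\lambda_i$ and the block are chosen afterwards. For each $n$ we put
$$\delta=e^{-\kappa n}.$$
We write $A\lesssim B$ if $A\le e^{C\eta n}B$ for large $n$, with $C$ independent of $\eta$ and of the block. By the choice of $\eta$, such factors are negligible compared with the fixed powers of $\delta$ below. Let $\mathcal Q_n$ be the grid of cubes of diameter $\delta$ in the chart.

**Proposition 3.** *Almost surely the following holds. Let $\sigma$ be as in Lemma 4, and let $\Lambda^*$ be the set of points of $\Lambda(g)\cap X_1$ where $\sigma$ has the given type. There are maps $\bar\sigma_n$, constant on each cube of $\mathcal Q_n$, such that*
$$m\{x\in\Lambda^*:\ d(\sigma(x),\bar\sigma_n(x))>2\delta^\epsilon\}\xrightarrow[n\to\infty]{}0 .$$

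**Proposition 4.** *Almost surely the following holds for large $n$, for all $Q,Q'\in\mathcal Q_n$ and all points $\sigma_0,\sigma_1$ of the projective space of $\mathbb V$. The set of $x\in\Lambda(g)\cap Q\cap g^{-n}Q'$ for which some $\sigma\in Y(E(x))$ satisfies*
$$d(\sigma,\sigma_0)\le2\delta^\epsilon\quad\text{and}\quad d(D_xg^n\sigma,\sigma_1)\le2\delta^\epsilon$$
*has measure at most $\delta^{2d+\epsilon\alpha/4}$.*

*Proof of Theorem 1.* Countably many choices of the above data suffice, so almost every $g$ satisfies both propositions for all of them. Suppose such a $g$ has a multiple exponent on a subset of $X_0$ of positive measure.

Passing to subsets of positive measure, we fix the multiplicities, the index $i_*$, the type of $\sigma$ and a gap $2\chi$. This determines $\eta$. We then fix the $\lambda_i$, representing a zero exponent by $0$, and a block with $m(\Lambda^*)>0$.

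By the mean ergodic theorem, $m(\Lambda^*\cap g^{-n}\Lambda^*)\ge m(\Lambda^*)^2/2$ for infinitely many $n$. By Proposition 3, on at least half of this set both $x$ and $g^nx$ satisfy $d(\sigma,\bar\sigma_n)\le2\delta^\epsilon$. There are $O(\delta^{-2d})$ pairs of cubes, so some pair $(Q,Q')$ carries a measure at least $\delta^{2d}/C$ of such points. Since $D_xg^n\sigma(x)=\sigma(g^nx)$, this contradicts Proposition 4. ∎

*Proof of Theorem 2.* A zero exponent of a symplectic map has even multiplicity, so a simple spectrum has none. By Pesin's theorem [BP], the set of points with nonzero exponents is, modulo zero, a countable union of ergodic components of positive volume. This gives item 1.

For item 2, smooth symplectomorphisms are $C^r$-dense [Zeh]. Partial hyperbolicity is open and gives a positive exponent at every regular point, so Theorem 1 applies. ∎

**Question.** In the volume preserving case, Theorem 1 leaves room for one zero exponent, and our proof does not remove it. Can it always be removed? Does Theorem 1 extend to SRB measures of dissipative systems?

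## 4. Proof of Proposition 3

### 4.1. Models and cross coordinates

Given $n$, let $\tau$ be the power of $2$ in $(\delta^{1-2\epsilon}/2,\delta^{1-2\epsilon}]$, and define $g_\flat$ as in Lemma 1. A *model* is a pair $(g',y)$ with $g'\in\mathcal G$, $d_{C^1}(g',g_\flat)\le\delta^{1/2}$ and $y\in\Lambda(g')$. The set of models does not depend on $\omega^\sharp$. It contains $(g,y)$ for every $y\in\Lambda(g)$.

Along the orbit of a model, for $0\le t\le t'\le2n$, put
$$L_{t,t'}=e^{\lambda(t'-t)}\,Dg'^{\,t-t'}\pi(t').$$
These maps, and their inverses on $E$, have norm $\lesssim1$. Lemma 2 and a telescoping sum give:

**(4.1)** If two models are at distance $\lesssim\delta^{1/2}$ throughout $[t,t']$, then their projections at these times and their maps $L_{t,t'}$ differ by $\lesssim\delta^{\alpha/2}$.

For $\mathbf x\in\mathbf M^{n+1}$, let $\Delta(\mathbf x)$ be its uniform distance to the set of model segments $(y_0,\dots,y_n)$. Choose measurably a closest model, and put
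$$w(\mathbf x)=\min\big(1,(2-\delta^{-1/2}\Delta(\mathbf x))^+\big),\qquad L(\mathbf x)=L_{0,n}.$$
We write $w(x),L(x)$ for the values on the $g$-orbit of $x$, and $w_\flat(x),L_\flat(x)$ for the values on its $g_\flat$-orbit.

Let $*\in\{u,cu\}$ and $p=\dim E^*$. Take a smooth partition of unity $(\vartheta_\varpi)$ on the Grassmannian of $p$-planes of $\mathbb R^D$, indexed by the coordinate projections $\varpi:\mathbb R^D\to\mathbb R^p$, with $\varpi$ injective on the planes in the support of $\vartheta_\varpi$. Then $w$ is a finite sum of weights $W=w\,\vartheta_\varpi(E^*(y_n))$. By (4.1):

**(4.2)** On two $\delta^{3/4}$-close sequences, the values of $W$ differ by $\lesssim\delta^{\alpha/2}$. So do the values of $L$, when $w$ is positive on both.

Let $P\subset\mathbb R^d$ be a linear graph of slope at most $1$ over $\mathbb R^*$, and let $b_P$ be the projection along $P$ onto the other coordinates. Fix a model with $\vartheta_\varpi(E^*(y_n))>0$. For $\bar g\in\{g,g_\flat,g'\}$ put
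$$U_{\bar g}=\{x:\ d(\bar g^tx,y_t)<\delta^{1/4},\ 0\le t\le n\},\qquad\Theta_{\bar g}(x)=(b_Px,\ \varpi\bar g^nx)\in\mathbb R^d .$$
We also consider the linear problem, with $\zeta_t\in T_{y_t}\mathbf M$,
$$\zeta_{t+1}=D_{y_t}g'\zeta_t+\phi_t,\qquad b_P\zeta_0=b_0,\qquad\varpi\zeta_n=b_1.\tag{4.3}$$

**Lemma 5.** *Problem (4.3) has a unique solution, and its solution operator has norm $\lesssim1$ in the uniform norms. Moreover:*

1. *$\Theta_{\bar g}(U_{\bar g})$ contains the ball of radius $\delta^{1/3}$ around $\Theta_{g'}(y)$. On $U_{\bar g}$ we have $\max_td(\bar g^tx,\bar g^tx')\lesssim|\Theta_{\bar g}x-\Theta_{\bar g}x'|$.*
2. *On $U_{\bar g}$, the Jacobian of $\Theta_{\bar g}$ is $1+O(\delta^{1/5})$ times that of $\Theta_{g'}$ at $y$, and $D\bar g^nP$ is $\delta^{1/5}$-close to $E^*(y_n)$.*
3. *Let $x\in U_{g_\flat}$, $x'\in U_g$ and $x_t=g_\flat^tx$. Solve (4.3) with $(b_0,b_1)=\Theta_gx'-\Theta_{g_\flat}x$ and with $\phi_t$ the projection of $g(x_t)-g_\flat(x_t)$. If these data have size at most $\theta$, then $g^tx'=x_t+\zeta_t+O(\delta^{1/5}\theta)$.*

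*Proof.* Write $\zeta=\zeta^++\zeta^-$ along $E^*$ and its invariant complement. Solve for $\zeta^+$ backwards from time $n$, and for $\zeta^-$ forwards from time $0$. All the operators involved have norm $\lesssim1$. The boundary conditions express $\zeta_0^-$ in terms of $(\zeta_0^+,b_0)$, and $\zeta_n^+$ in terms of $(\zeta_n^-,b_1)$. The resulting feedback $\zeta_0^-\mapsto\zeta_n^-\mapsto\zeta_n^+\mapsto\zeta_0^+\mapsto\zeta_0^-$ has norm $\lesssim e^{-\chi n}$. This proves the first claim.

Use the projections onto $T_{y_t}\mathbf M$ as coordinates near $y_t$. On the product of the balls of radius $\delta^{1/4}$, consider
$$\mathcal F_{\bar g}(x_0,\dots,x_n)=\big(b_Px_0,\ (x_{t+1}-\bar gx_t)_t,\ \varpi x_n\big).$$
Let $\mathbb L$ be the operator of (4.3). Then $\|D\mathcal F_{\bar g}-\mathbb L\|\le C\delta^{1/4}$, and $\mathcal F_{\bar g}-\mathcal F_{g'}=O(\delta^{1/2})$. So $\mathbb L^{-1}\mathcal F_{\bar g}$ differs from the identity by a map with Lipschitz constant $\lesssim\delta^{1/4}$. Items 1 and 3 follow from the contraction principle.

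Eliminating $x_1,\dots,x_n$ shows that $\det D\mathcal F_{\bar g}=\pm\det D\Theta_{\bar g}$ along orbits. The dimension is $d(n+1)$, so the Jacobian estimate follows. Finally, $D\bar g^nP$ is the range of $\partial x_n/\partial b_1$. This derivative differs by $\lesssim\delta^{1/4}$ from that of the linear problem, which is $(\varpi|E^*(y_n))^{-1}+O(e^{-\chi n/2})$. ∎

### 4.2. Lipschitz observables

A *box* is a subset of the chart of the form
$$B=\{(z,\ell(z)+z'):\ z\in I',\ |z'|_\infty\le\delta^{1+2\epsilon}\},$$
where $I'\subset\mathbb R^u$ is a cube with side in $[\delta^{3/4},2\delta^{3/4}]$ and $\ell$ is affine with slope at most $1$. We write $m_B$ for the normalized volume on $B$.

**Lemma 6.** *Almost surely the following holds for large $n$. Let $T(z,L)\in[0,1]$ vanish when $d(z,\mathbf M)\ge1$. Assume it is $\delta^{-1-4\epsilon}$-Lipschitz in $z\in\mathbb R^D$ and $\delta^{-2\epsilon}$-Lipschitz in $L$. Put $\Psi(x)=w(x)T(g^nx,L(x))$. Then, for every box $B$ and every $|v|\le\delta$,*
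$$|m_{B+v}(\Psi)-m_B(\Psi)|\le C\delta^\epsilon .$$

The exceptional event does not depend on $T$, so $T$ may depend on $g$.

*Proof.* We may assume that the direction $P$ of $B$ lies in a fixed $\delta$-net, since a change of slope by $\delta$ moves $B$ by $O(\delta^{7/4})$. We take $*=u$ and replace $w$ by one of the weights $W$. We condition on all random variables except $\omega^\sharp$.

*Step 1: linearization.* For $x$ with $W_\flat(x)>0$, consider (4.3) along its model, and put $x_t=g_\flat^tx$. Let $G_{x,t}$ be the map $\phi_t\mapsto\zeta_n$. Let $J_x$ be the map $v\mapsto\zeta_n$ for the datum $b_0=b_Pv$. In each case the other data are zero. Put
$$R(x)=g_\flat^nx+\tau\sum_{t<n}\sum_e\omega_e^\sharp\,G_{x,t}V_e(x_t).$$

Match $x$ with $x'$ when $\Theta_gx'=\Theta_{g_\flat}x+(b_Pv,0)$ and the $g$-orbit of $x'$ is $\delta^{3/4}$-close to the $g_\flat$-orbit of $x$ up to time $n$. By Lemma 5, each $x$ with $W_\flat(x)>0$ and each $x'$ with $W(x')>0$ has exactly one match. The matching has Jacobian $1+O(\delta^{1/5})$. The vector $x'-x-v$ lies in $P$ and has size $\lesssim\delta^{1-2\epsilon}$. Moreover, by Lemmas 1 and 5,
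$$g^nx'=R(x)+J_xv+O(\delta^{6/5-2\epsilon}).$$
With (4.2) and the Lipschitz bounds on $T$, this gives
$$\int W\,T(g^nx',L)\,dm_{B+v}=\int W_\flat\,T\big(R(x)+J_xv,L_\flat\big)\,dm_B+O(\delta^\epsilon).\tag{4.4}$$

*Step 2: a Fourier estimate.* Partition $\{W_\flat>0\}$ into at most $\delta^{-C}$ classes on which $x$, $J_x$ and $L_\flat(x)$ vary by at most $\delta^3$. Here $C$ depends only on $D$, and the partition does not depend on $\omega^\sharp$. For a class $A$, let $J,L$ be the values at one of its points, and put
$$\mu_A=R_*(W_\flat\,m|_A),\qquad\Xi_A=\{\xi\in\mathbb R^D:\ |\xi|\le2\delta^{-2},\ |J^*\xi|\ge\delta^{-1+\epsilon}\}.$$
For $\xi\in\Xi_A$ we have
$$\mathbb E|\hat\mu_A(\xi)|^2\le\iint_{A\times A}\big|\mathbb E\,e^{i\xi\cdot(R(x)-R(\tilde x))}\big|\,dm(x)\,dm(\tilde x).$$

Fix $\tilde x$ and let $\Sigma$ be its $g_\flat$-orbit segment. The points of $A$ satisfy the hypotheses of Lemma 3 for $g_\flat$, by Lemma 5(2) and because $\delta^{1/2}\ll\rho$. So, outside a set of measure $e^{-\chi n/4}$, the point $x$ has an isolated time $t$.

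Let $\Pi$ be the projection of $T_{y_n}\mathbf M$ onto $\ker\varpi$ along $E^u$, and let $\pi^0$ be the projection onto $E^0$. Since $t\in[\beta n,(1-\beta)n]$, the solution of (4.3) gives
$$G_{x,t}=\Pi\,Dg'^{\,n-t-1}\pi^0(t+1)+O(e^{-\beta\chi n/2}).$$
Likewise, if $\zeta$ is the solution defining $J_xv$, then $J_xv=\Pi\,Dg'^{\,n-t-1}\pi^0\zeta_{t+1}+O(e^{-\chi n/2}|v|)$, with $|\zeta_{t+1}|\lesssim|v|$. As $\kappa\ll\beta\chi$, these formulas imply $|G_{x,t}^*\xi|\gtrsim\delta^{-1+\epsilon}$.

Choose a site $q$ within $\rho$ of $x_t$. By Lemma 1(2), some coordinate $e$ of $\omega_q$ satisfies
$$\tau\,|\xi\cdot G_{x,t}V_e(x_t)|\ge\delta^{-\epsilon/2}.$$
By Lemma 1(1), the variable $\omega_e^\sharp$ occurs nowhere else in $R(x)-R(\tilde x)$. The inner expectation is therefore smaller than any power of $\delta$. Hence $\mathbb E|\hat\mu_A(\xi)|^2\le2e^{-\chi n/4}$.

Integrate in $\xi$ and sum over $A$, $P$ and $\varpi$. For small $\kappa$, Markov's inequality and the Borel–Cantelli lemma show that almost surely, for large $n$ and all these choices,
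$$\|\hat\mu_A\|_{L^2(\Xi_A)}\le e^{-\chi n/16}.\tag{4.5}$$

*Step 3: conclusion.* Let $\phi$ be a Schwartz kernel whose Fourier transform equals $1$ on the unit ball and vanishes outside the ball of radius $2$. Write $\phi_r$ for its rescaling to width $r$, on $\mathbb R^D$ or $\mathbb R^d$. For a class $A$, put
$$T_0=T(\cdot,L),\qquad T_1=T_0*\phi_{\delta^2},\qquad T_2=\int T_1(\cdot+Jv')\,\phi_{\delta^{1-\epsilon}}(v')\,dv'.$$
Then $\|T_0-T_1\|_\infty\le C\delta^{1-4\epsilon}$ and $\|T_2(\cdot+Jv)-T_2\|_\infty\le C\delta^\epsilon$. The function $T_1-T_2$ has bounded $L^2$ norm, and its Fourier transform is supported in $\Xi_A$. By (4.5),
$$\Big|\int\big(T_0(\cdot+Jv)-T_0\big)\,d\mu_A\Big|\le C\delta^\epsilon m(A)+Ce^{-\chi n/16}.$$
Sum over the classes contained in $B$. Those crossing $\partial B$ have relative measure $O(\delta)$. Since $m(B)\ge\delta^{2d}$ and $\kappa$ is small, the lemma follows from (4.4) applied with $v$ and with $0$. ∎

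### 4.3. Observables defined along stable manifolds

Fix $g$ satisfying Lemma 6, and write $\Lambda=\Lambda(g)$. Call $y'\in\Lambda^*$ a *witness* for $z$ if $z\in W^s(y'_n)$ and $d(z,y'_n)<\delta^{1/2}$.

Let $F$ be a $\delta^{-\epsilon}$-Lipschitz function from the projective space of $\mathbb V$ to $[0,1]$. With $\mathbf v$ a unit vector representing $\sigma(y'_n)$, put
$$S(z,L)=\sup_{y'}\ \big(1-\delta^{-1/2}d(z,y'_n)\big)\,F([L\mathbf v])\,\min\big(1,\delta^{-\epsilon/2}|L\mathbf v|\big).$$
The supremum is over the witnesses for $z$, and $S=0$ if there is none. The function $S$ is universally measurable, and it is $\delta^{-2\epsilon}$-Lipschitz in $L$ on the matrices of models. Put
$$\Phi(x)=w(x)\,S(g^nx,L(x)).$$
If $w(x)>0$ and $y'$ is a witness for $g^nx$, then $|L(x)\mathbf v|\gtrsim1$ by (4.1). In that case the last factor in $S$ equals $1$.

**Lemma 7.** *For large $n$, for every such $F$, every box $B$ and every $|v|\le\delta$, we have $|m_{B+v}(\Phi)-m_B(\Phi)|\le\delta^{\epsilon/2}$.*

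*Proof.* Let $\operatorname{pr}$ be the nearest point projection onto $\mathbf M$. For $o\in\mathbb R^D$ with $|o|\le\delta^{1+3\epsilon}$, put $\Phi_o(x)=w(x)S(\operatorname{pr}(g^nx+o),L(x))$. We claim that, for any two such vectors,
$$m_B(\Phi_o)\le m_B(\Phi_{o'})+\delta^{2\epsilon/3}.\tag{4.6}$$
The claim allows us to replace $S$ by the convolution of $S\circ\operatorname{pr}$ with a smooth kernel of radius $\delta^{1+3\epsilon}$, after extension by zero outside a tubular neighborhood. Lemma 6 then applies.

To prove (4.6), take $*=cu$ and $P=\mathbb R^u\times\mathbb R^0$, and replace $w$ by a weight $W$. Let $x$ be a point where the left integrand is positive, with model $y$ and with a witness $y'$ for $z=\operatorname{pr}(g^nx+o)$.

By Lemma 5, $g^n((x+P)\cap U_g)$ contains a graph $N$ of radius at least $\delta^{1/2}$ around $g^nx$. By Lemmas 5 and 2, its tangent spaces are at distance $\lesssim\delta^{\alpha/2}$ from $E^{cu}(y'_n)$. So near $z$, the manifold $W^s(y'_n)$ meets $\operatorname{pr}(N+o')$ at exactly one point $z'=\operatorname{pr}(g^nx'+o')$, where $x'\in x+P$. By transversality and Lemma 5(1), the orbits of $x$ and $x'$ are at distance $\lesssim\delta^{1+3\epsilon}$ up to time $n$.

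By (P1), two such stable manifolds which meet at $z$ or $z'$ coincide in the ball $B(z,\delta^{1/2})$. Hence $x'$ does not depend on the witness, and $x\mapsto x'$ is injective.

In the coordinates $\Theta_g$, this map fixes the first coordinate and acts on the second by stable holonomy. By (P2), Lemma 5(2) and Fubini's theorem, its Jacobian is $1+O(\delta^{\alpha/4})$.

The definition of $S$ gives $S(z',L)\ge S(z,L)-\delta^{1/4}$, and (4.2) controls the changes in $W$ and $L$. Finally, the points of $B$ whose image leaves $B$ have relative measure $\lesssim\delta^\epsilon$. This proves (4.6). ∎

We need two more properties of $\Phi$. The first is that, for almost every $x\in\Lambda$,
$$\big|\Phi(x)-1_{\Lambda^*}(x)F(\sigma(x))\big|\le\delta^\epsilon.\tag{4.7}$$
Indeed $(g,x)$ is a model, so $w(x)=1$, and $L(x)$ is $\lesssim\delta^{\alpha/2}$-close to the map $L_{0,n}$ of $x$ itself. If $g^nx$ has a witness $y'$, Lemma 4 gives $x\in\Lambda^*$ and $d(\sigma(x_n),\sigma(y'_n))\lesssim\delta^{\alpha/2}$. Conversely, each $x\in\Lambda^*$ is a witness for $g^nx$. Since $L_{0,n}\sigma(x_n)=\sigma(x)$, this yields (4.7).

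Second, let $w^+,L^+,\Phi^+$ be the objects at time $n^+=\lfloor(1+\epsilon)n\rfloor$, with the same $F$. Then
$$w^+\le w\qquad\text{and}\qquad\Phi\le\Phi^++(w-w^+)+\delta^\epsilon.\tag{4.8}$$
Indeed a model at time $n^+$ is a model at time $n$, and $w^+(x)>0$ implies $w(x)=1$. Take such an $x$ and a witness $y'$ for $g^nx$. By (P1), and since $\kappa\ll\epsilon\chi$, the point $y'$ is also a witness at time $n^+$, with $d(x_{n^+},y'_{n^+})\le\delta$.

By (4.1) on $[0,n]$ and on $[n,n^+]$, the map $L^+(x)$ is $\lesssim\delta^{\alpha/2}$-close to $L(x)L'_{n,n^+}$, where $L'$ is taken along $y'$. As $L'_{n,n^+}\sigma(y'_{n^+})=\sigma(y'_n)$, the contribution of $y'$ to $S$ decreases by at most $\delta^\epsilon$. This gives (4.8).

### 4.4. Summing over the scales

Start from a large $n_0$ and put $n_{j+1}=\lfloor(1+\epsilon)n_j\rfloor$. We use the index $j$ for objects at time $n_j$.

On each unstable graph over $I$ through a point of $\Lambda$, lift the Lebesgue measure of $I$. Integrate these lifts against Lebesgue measure on a transversal, and call the result $\tilde m$. By absolute continuity of the unstable lamination, $\tilde m$ is comparable to $m$ on the union of these graphs.

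Cut the graphs into pieces lying over dyadic subcubes of $I$ with side comparable to $\delta_0^{1/2}$. Let $\mathsf D(x)$ be the piece containing $x$. By Lemma 4, $\sigma(\mathsf D\cap\Lambda^*)$ has diameter at most $\delta_0^\epsilon$. Put
$$F_{\mathsf D}=\min\big(1,\ \delta_0^{-\epsilon}\,d(\cdot,\sigma(\mathsf D\cap\Lambda^*))\big),$$
with $F_{\mathsf D}=1$ if $\mathsf D\cap\Lambda^*$ is empty. Let $\Phi_j^{\mathsf D}$ be the associated observable at time $n_j$. With $\mathsf k_j$ the uniform probability on the ball of radius $\delta_j$ in $\mathbb R^d$, define
$$\mathcal E_j=\iint\Phi_j^{\mathsf D(x)}(x+v)\,d\tilde m(x)\,d\mathsf k_j(v).$$

Subdivide each piece dyadically down to side about $\delta_j^{3/4}$. Each subpiece is $O(\delta_j^{3/2})$-close to an affine graph. Replace it by the corresponding box with the same mass. After convolution with $\mathsf k_j$ or $\mathsf k_{j+1}$, the relative error in total variation is $O(\delta_j^\epsilon)$.

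By Lemma 7, we may thus replace $\mathsf k_j$ by $\mathsf k_{j+1}$ in $\mathcal E_j$ at a cost $C\delta_j^{\epsilon/2}$. Using (4.8) and $\tilde m*\mathsf k_{j+1}\le Cm$, we get
$$\mathcal E_j\le\mathcal E_{j+1}+C\int(w_j-w_{j+1})\,dm+C\delta_j^{\epsilon/2}.\tag{4.9}$$

The set $\{(g',y):y\in\Lambda(g')\}$ is compact, so $w\to1_\Lambda$ pointwise as $n\to\infty$. Moreover $F_{\mathsf D(x)}(\sigma(x))=0$ on $\Lambda^*$. By (4.7) and the continuity of translations in measure, $\mathcal E_j\to0$ as $j\to\infty$. Summing (4.9), we obtain
$$\mathcal E_0\le C\int(w_0-1_\Lambda)\,dm+C\delta_0^{\epsilon/2}\xrightarrow[n_0\to\infty]{}0 .$$

If $x$ and $x+v$ lie in $\Lambda^*$ and $d(\sigma(x),\sigma(x+v))>2\delta_0^\epsilon$, then $F_{\mathsf D(x)}(\sigma(x+v))=1$. By (4.7), it follows that
$$\sum_{Q\in\mathcal Q_{n_0}}\frac{(m\times m)\{(x,x')\in(Q\cap\Lambda^*)^2:\ d(\sigma(x),\sigma(x'))>2\delta_0^\epsilon\}}{m(Q)}\longrightarrow0 .$$
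By the Lebesgue density theorem, the cubes in which $\Lambda^*$ has density less than $1/2$ carry a vanishing part of $\Lambda^*$. In each other cube, choose $x_Q\in Q\cap\Lambda^*$ for which the measure of the exceptional $x'$ is at most the average, and set $\bar\sigma_{n_0}=\sigma(x_Q)$ on $Q$. This proves Proposition 3. ∎

## 5. Proof of Proposition 4

We replace $2\delta^\epsilon$ by $3\delta^\epsilon$ and take $\sigma_0,\sigma_1$ in a $\delta^\epsilon$-net. This leaves $O(\delta^{-2d-2\dim\mathbb V})$ choices of $(Q,Q',\sigma_0,\sigma_1)$. Fix one, and let $Z(g)$ be the set in the proposition.

### 5.1. Changing one derivative

**Lemma 8.** *Fix points $x_0,\dots,x_n$, a time $t\in[\beta n,(1-\beta)n]$, and linear maps $A_{t'}$ for $t'\ne t$. Consider all $g\in\mathcal G$ having this orbit segment and these derivatives, and such that $x_0\in Z(g)$. The corresponding maps $D_{x_t}g$ form a set $\mathcal A$ of Haar measure $\lesssim\delta^{\epsilon\alpha/2}$ among the conservative linear maps $T_{x_t}\mathbf M\to T_{x_{t+1}}\mathbf M$.*

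*Proof.* Put $r=\delta^{\epsilon/2}$. Let $A$ and $Ae^X$ belong to $\mathcal A$, with $\|X\|\le r$. Let $g,g'$ be corresponding maps. Let $\sigma,\sigma'$ be the structures given by the definition of $Z$, and write $\sigma(t'),\sigma'(t')$ for their iterates. The projections $\pi$ refer to $g$.

At times $0$ and $n$ the two structures are $6r^2$-close, and $\pi$ fixes the unprimed one. The projections commute with $Dg$, and the iterates of $Dg$ have distortion $\lesssim1$ on $E$. Transporting forwards from time $0$ and backwards from time $n$, we get at time $t$
$$d\big(\pi\sigma'(t),\sigma(t)\big)\lesssim r^2,\qquad d\big(\pi e^X\sigma'(t),\sigma(t)\big)\lesssim r^2 .$$

Since $|\log r|\ll\beta n$, Lemma 2 gives $\|\pi-\pi'\|\lesssim r^\alpha$ at time $t$. Hence, on the range of $\pi'$, the maps $\pi e^X$ and $(1+\pi X\pi)\pi$ differ by $\lesssim r^{1+\alpha}$. The infinitesimal action of $\pi X\pi$ on $\sigma(t)$ therefore satisfies
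$$|(\pi X\pi)\cdot\sigma(t)|\lesssim r^{1+\alpha}.\tag{5.1}$$

The linear map $X\mapsto(\pi X\pi)\cdot\sigma(t)$ has norm $\gtrsim1$. To see this, use a unimodular or symplectic basis adapted to the splitting, with distortion $\lesssim1$. In the symplectic case, $E_i$ and $E_j$ are orthogonal for the form unless $\lambda_i+\lambda_j=0$. So the block diagonal $X$ induce all of $\mathfrak{sp}(E)$ if we are in the symplectic case with $\lambda=0$, and at least $\mathfrak{sl}(E)$ otherwise. These algebras fix no point of the compact set $Y(E)$, which gives the lower bound.

By (5.1), the set $\mathcal A$ has relative measure $\lesssim r^\alpha$ in the $r$-ball around each of its points. A covering with bounded overlap concludes the proof. ∎

### 5.2. A moment estimate

We estimate $\mathbb E\,[m(Z(g))^K]$, which is the expected measure of the tuples $(x^1,\dots,x^K)\in Z(g)^K$.

By Lemma 3, outside a set of tuples of measure $Ke^{-\chi n/4}$, each $x^j$ has an isolated time $t_j$, where $\Sigma$ is the union of the other segments. Choose a site $q_j$ within $\rho$ of $x^j_{t_j}$. All other points of all segments are then at distance more than $5\rho$ from $q_j$. There are $e^{o(n)}$ possible lists $(t_j,q_j)_j$.

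Fix one list, and condition on all parameters except $\omega_{q_1},\dots,\omega_{q_K}$. Let $g_*$ be the map with these $K$ parameters equal to zero. By Lemma 1(1), on the event under consideration, the $j$-th segment and its derivatives are those of $g_*$ except at step $t_j$. At that step they depend only on $x^j$ and $\omega_{q_j}$.

The event is contained in the product of its projections to the variables $(x^j,\omega_{q_j})$. We bound the measure of each projection as follows.

- The point $x^j$ lies in $Q$, which has measure $O(\delta^d)$.
- Given $x^j$, the $1$-jet $(z,A)$ of $g$ at $g_*^{t_j}x^j$ has density at most $e^{o(n)}$, by Lemma 1(2).
- The point $z$ lies in $g_*^{-(n-t_j-1)}Q'$. This set has measure $O(\delta^d)$, because $g_*$ preserves $m$.
- Given $x^j$ and $z$, the map $A$ lies in a set of measure $\lesssim\delta^{\epsilon\alpha/2}$, by Lemma 8.

So each projection has measure $\lesssim\delta^{2d+\epsilon\alpha/2}$. Summing over the lists, we get for large $n$
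$$\mathbb E\,[m(Z(g))^K]\le\delta^{K(2d+\epsilon\alpha/3)}+Ke^{-\chi n/4}.$$
By Markov's inequality,
$$\mathbb P\big(m(Z(g))>\delta^{2d+\epsilon\alpha/4}\big)\le\delta^{K\epsilon\alpha/12}+Ke^{-\chi n/4}\delta^{-3dK}.$$

Choose $K$ with $K\epsilon\alpha/12>2d+2\dim\mathbb V+1$, and then $\kappa$ small. The sum of these probabilities over all $(Q,Q',\sigma_0,\sigma_1)$ is $O(\delta)$, which is summable in $n$. The Borel–Cantelli lemma proves Proposition 4, and with it Theorems 1 and 2. ∎

## References

[ASV] A. Avila, J. Santamaria, M. Viana, *Holonomy invariance: rough regularity and applications to Lyapunov exponents*, Astérisque 358 (2013).

[AV] A. Avila, M. Viana, *Extremal Lyapunov exponents: an invariance principle and applications*, Invent. Math. 181 (2010).

[BB] A. Baraviera, C. Bonatti, *Removing zero Lyapunov exponents*, Ergodic Theory Dynam. Systems 23 (2003).

[BP] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge University Press, 2007.

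[Boc] J. Bochi, *$C^1$-generic symplectic diffeomorphisms: partial hyperbolicity and zero centre Lyapunov exponents*, J. Inst. Math. Jussieu 9 (2010).

[BV] C. Bonatti, M. Viana, *Lyapunov exponents with multiplicity 1 for deterministic products of matrices*, Ergodic Theory Dynam. Systems 24 (2004).

[Bur] D. Burguet, *SRB measures for partially hyperbolic systems with one-dimensional center subbundles*, arXiv preprint, 2024.

[CM] Y. Cao, Z. Mi, *Physical measures for partially hyperbolic systems with $u$-definite subbundles*, arXiv:2610.24743.

[COSY] P. Carrasco, D. Obata, R. Saghin, J. Yang, *Expanding on average diffeomorphisms*, arXiv:2610.25559.

[KH] V. Kaloshin, B. Hunt, *Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I*, Ann. of Math. 165 (2007).

[Led] F. Ledrappier, *Positivity of the exponent for stationary sequences of matrices*, Lecture Notes in Math. 1186 (1986).

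[LS] F. Ledrappier, J.-M. Strelcyn, *A proof of the estimation from below in Pesin's entropy formula*, Ergodic Theory Dynam. Systems 2 (1982).

[LMY] C. Liang, K. Marin, J. Yang, *Lyapunov exponents of part
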